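# Capitulation in extensions of least degree.

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a number field whose ideal class group has exponent $e$ and rank $r$. We show that the least degree of an extension of $F$ in which every ideal of $F$ becomes principal lies between two positive multiples of $e+r$, with constants depending only on $[F:\mathbb Q]$. If $F$ has a real place and $r<e$, this degree is exactly $e$. Both statements follow from a theorem which makes a prescribed group of $S$-ideal classes capitulate in a prescribed degree.

## 0. Introduction.

Let $F$ be a number field with ideal class group $C_F$. Write $h_F$, $e$ and $r$ for the order, the exponent and the least number of generators of $C_F$. A finite extension $K/F$ is *principalizing* if the capitulation map $j_{K/F}\colon C_F\to C_K$ is zero. Let $m_F$ be the least degree of such an extension. Taking norms shows that $e$ divides $m_F$, and Furtwängler's Principal Ideal Theorem [5] gives $m_F\le h_F$. These bounds are far apart, since $h_F$ can be as large as $e^r$.

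Hilbert's Theorem 94 and Suzuki's generalization [16] show that at least $[K:F]$ classes capitulate in an unramified abelian extension $K/F$. González-Avilés [6], whose paper is our starting point, studied capitulation in arbitrary Galois extensions through the cohomology of the units, and extended Theorem 94 to ramified cyclic extensions. None of these lower bounds exceeds $[K:F]$. Gras [7], Kurihara [12] and Bosca [3] principalize ideals by composing $F$ with abelian extensions of a subfield, but they allow the degree to be large. Particular fields with $m_F<h_F$ are known (see, e.g., [10]), but we know of no earlier general upper bound better than $h_F$.

In this paper we determine the order of magnitude of $m_F$ for every number field:
$$m_F\asymp e+r,$$
with constants depending only on $[F:\mathbb Q]$. If $F$ has a real place, we prove that
$$m_F\le e+r,\qquad\text{and}\qquad m_F=e\ \text{ whenever }\ r<e.$$
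See Theorem 6.1. The main step is Theorem 5.1. It says that, if $F\ne\mathbb Q$ has a real place, then *every subgroup $C\subset C_F$ which is killed by $n$ and has fewer than $n$ generators capitulates in infinitely many extensions of degree $n$*. Thus up to $n^{n-1}$ prescribed classes capitulate in degree $n$. For odd $n$ we may allow $n$ generators, and the capitulation kernel can be made equal to $C$. All results are unconditional and hold for $S$-class groups. The exact value of $m_F$ remains open in general when $r\ge e$ or $F$ is totally imaginary (see Remark 6.3).

Section 2 proves the lower bound for $m_F$. Section 3 reduces capitulation to an interpolation problem: find a polynomial of degree $n$, with root $\theta$, such that the elements $(\theta-z_i)/(\theta-z_j)$ generate ideals coming from $F$. Section 4 proves a local-global principle for this problem, subject to a condition on Hilbert symbols. Section 5 satisfies that condition by ordering the points $z_i$ suitably at a real place. Section 6 gives the applications to $m_F$.

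Several ideas are borrowed. Units of the form $\theta-z_i$ appear in the work of Ankeny, Brauer and Chowla [1]. The link between interpolation and torsion in class groups is also known; see [2]. Linear patterns of primes are combined with reciprocity as in [9], using Kai's theorem [11]. The use of primes $p$ for which $p-1$ has few small factors comes from Gupta and Murty [8]. Morgan, Rapinchuk and Sury [13] exploit, as we do, the fact that a unit of infinite order generates an open subgroup at a prime of degree one.

## 1. Settings and notations.

Let $F$ be a number field of degree $d$, with unit group $U_F$, Hilbert class field $H$ and absolute Galois group $G_F$. A *prime* is a finite place. Let $S$ be a finite set of places containing the archimedean ones, and put $s=\#S$. We write $\mathcal O_{F,S}$, $U_{F,S}$ and $C_{F,S}$ for the $S$-integers, the $S$-units and the $S$-class group, and $j_{K/F,S}$ for the $S$-capitulation map. The *rank* of a finite abelian group is its least number of generators. Quadratic Hilbert symbols $(\ ,\ )_v$ take values in $\mathbb F_2$. The *size* of an element of $F$ is the largest absolute value of its conjugates.

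Let $\chi=(\chi_\ell)\colon G_F\to\widehat{\mathbb Z}^*$ be the cyclotomic character. A positive integer $W$ is *admissible* for $F$ if
$$\chi(\sigma)-1\in W\,\widehat{\mathbb Z}^*\tag{1}$$
for some $\sigma\in G_F$. Such a $W$ is even. If $F$ has a real place, complex conjugation shows that $2$ is admissible. In general there is an admissible $W$ depending only on $d$. Indeed, the index of $\chi(G_F)$ divides $d$. So we may take $\chi(\sigma)=g^d$, where $g_2=3$ and $g_\ell$ is a topological generator of $\mathbb Z_\ell^*$ for odd $\ell$.

We will use the following three known results.

**Theorem 1.1** (Kai [11, Theorem 13.1]; see also Theorem 1.1 there). *Let $\Sigma$ be a finite set of places containing the archimedean ones. Let $\psi_1,\dots,\psi_t\in\mathcal O_{F,\Sigma}[X_0,\dots,X_n]$ have degree one and pairwise linearly independent linear parts. Assume that, for each $v\notin\Sigma$, some $X\in\mathcal O_F^{n+1}$ makes every $\psi_k(X)$ a unit at $v$. Prescribe signs at the real places which are attained by the linear parts at some point of $(F\otimes\mathbb R)^{n+1}$. Then, for large $Y$, there are $\gg Y^{d(n+1)}(\log Y)^{-t}$ vectors $X\in\mathcal O_F^{n+1}$ of size at most $Y$ for which every $\psi_k(X)$ has the prescribed signs and generates a nonzero prime ideal of $\mathcal O_{F,\Sigma}$.*

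**Lemma 1.2.** *Let $E/\mathbb Q$ be a finite Galois extension, let $\mathcal C$ be a conjugacy class of its Galois group, and let $M$ be a positive even integer. Assume that $(p-1)/M$ is an integer prime to $M\operatorname{disc}(E)$ for all large $p$ with Frobenius class $\mathcal C$. Then there exists $\delta\in(0,1/2)$ such that, for large $x$, there are $\gg x/(\log x)^2$ such primes $p\in(x,2x]$ for which every prime factor of $(p-1)/M$ exceeds $x^\delta$.*

*Proof.* For $q$ prime to $M\operatorname{disc}(E)$ we have $E\cap\mathbb Q(\mu_q)=\mathbb Q$. By Murty and Murty [14], the primes of class $\mathcal C$ satisfy the Bombieri–Vinogradov estimate for such moduli $q\le x^\alpha$, for some $\alpha>0$. Apply the fundamental lemma of the sieve [4, Chapter 6] to the numbers $p-1$, sifting by the primes up to $x^\delta$ which do not divide $M\operatorname{disc}(E)$. ∎

**Theorem 1.3** (Kummer theory; see [15]). *Let $c_1,\dots,c_n$ be multiplicatively independent elements of a number field $k$, and let $Q$ be a positive integer. The action of $G_k$ on the $\ell$-power roots of $1,c_1,\dots,c_n$, for $\ell\mid Q$, has open image in $\prod_{\ell\mid Q}(\mathbb Z_\ell^n\rtimes\mathbb Z_\ell^*)$.*

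We also recall Sah's lemma: if $E/F$ is abelian and contains $\mu_m$, then $H^1(\operatorname{Gal}(E/F),\mu_m)=(F^*\cap E^{*m})/F^{*m}$ is killed by $\chi(\sigma)-1$ for every $\sigma\in G_F$.

## 2. The rank of the capitulation kernel.

**Proposition 2.1.** *Let $[K:F]=n$. Then $\operatorname{Ker}j_{K/F,S}$ is killed by $n$ and has rank at most $n(s+1)$. If $K/F$ has no proper intermediate field and ramifies at a prime outside $S$ not dividing $n$, the rank is at most $(n-1)s$.*

*Proof.* Taking norms shows that $n$ kills the kernel. Let $p\mid n$, and let $\rho$ be the $p$-rank of the kernel. Put $\varepsilon_F=1$ if $\mu_p\subset F$ and $\varepsilon_F=0$ otherwise, and define $\varepsilon_K$ likewise.

Let $V\subset F^*/F^{*p}$ consist of the classes of generators of $p$-th powers of capitulating $S$-ideals. Then $\dim V=\rho+s-1+\varepsilon_F$. The image of $V$ in $K^*/K^{*p}$ lies in $U_{K,S}/U_{K,S}^p$, whose dimension is at most $ns-1+\varepsilon_K$. If the kernel of this map has dimension $\kappa$, then $p^\kappa$ divides $[K(\mu_p):F]$ by Kummer theory, so $p^\kappa\mid n$. Hence
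$$\rho\le(n-1)s+\varepsilon_K-\varepsilon_F+\kappa\le n(s+1).$$
Adjoining $\mu_p$, or a $p$-th root of an element of $V$, causes no ramification outside $S$ and $p$. So the additional hypotheses give $\varepsilon_K=\varepsilon_F$ and $\kappa=0$. ∎

## 3. Interpolation data.

Fix $n\ge2$ and put $I=\{0,\dots,n\}$. A *datum* over a field $k$ is a pair $(z,B)\in k^I\times(k^*)^I$ in which the $z_i$ are distinct. Its *polynomial* is the unique $f\in k[x]$ of degree at most $n$ with $f(z_i)=B_i$ for all $i$. We regard $f$ as a binary form of degree $n$, so that it has $n$ roots in $\mathbb P^1(\bar k)$. For a root $\theta$, set
$$\beta_{ij}(\theta)=\frac{\theta-z_i}{\theta-z_j},\qquad\beta_{ij}(\infty)=1.$$
The product of these numbers over all roots is $B_i/B_j$.

Now let $k=F_v$, where $v$ is a prime. The pair $(i,j)$ is *balanced* if $\operatorname{ord}_v\beta_{ij}(\theta)$ is the same for all roots $\theta$. The common value is then $\operatorname{ord}_v(B_i/B_j)/n$. The datum is *balanced* if all pairs are. By continuity of roots, these conditions are open in $(z,B)$. The definition immediately gives the following.

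**Lemma 3.1.** *Let $(z,B)$ be a datum over $F$ whose polynomial is irreducible of degree $n$, with root $\theta$. Assume that $(i,j)$ is balanced at every $v\notin S$ and that $B_i/B_j$ generates the $S$-ideal $\mathfrak a^n$. Then $\beta_{ij}(\theta)$ generates the extension of $\mathfrak a$ to $F(\theta)$.* ∎

**Lemma 3.2.** *Let $(z,B)$ be a datum over $F_v$.*

*(a) If $z=\lambda B$ with $\lambda\in F_v^*$, then $(i,j)$ is balanced whenever $B_i/B_j$ is a unit.*

*Further, the datum is balanced in each of the following cases.*

*(b) The $z_i$ are integral and the $B_i$ are units. The differences $z_i-z_j$ $(i<j)$ are units, with at most one exception. For that pair, $\operatorname{ord}_v(z_i-z_j)=1$ and $B_i\equiv B_j\pmod v$.*

*(c) The $z_i$ are integral and distinct modulo $v$. For some $j$ and some integer $k>0$, we have $\operatorname{ord}_vB_j=nk$ and $B_i\equiv(z_i-z_j)^n\pmod{v^{nk}}$ for all $i\ne j$.*

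*(d) For some $j$ and some integer $k>0$, we have $\operatorname{ord}_vB_j=-nk$ and $\operatorname{ord}_vz_j=-k$. The other $B_i$ are units, and the other $z_i$ are integral and distinct modulo $v$.*

*Proof.* In (a) we have $f=x/\lambda$. Its roots are $0$ and $\infty$, where $\beta_{ij}$ takes the values $B_i/B_j$ and $1$.

We next note that, if $f$ and $z_i$ are integral and $B_i$ is a unit, then every finite root satisfies
$$\operatorname{ord}_v(\theta-z_i)=\min(0,\operatorname{ord}_v\theta).\tag{2}$$
Indeed, if $\theta$ is integral, then $\theta-z_i$ divides $f(z_i)$.

In (b) the exceptional pair, if present, is interpolated by an integral linear polynomial. The Chinese remainder theorem in $\mathcal O_v[x]$ then shows that $f$ is integral. By (2), every $\beta_{ij}(\theta)$ is a unit.

In (c), Lagrange's formula gives $f\equiv(x-z_j)^n\pmod{v^{nk}}$. Hence $f$ has degree $n$ and unit leading coefficient, and $\operatorname{ord}_v(\theta-z_j)\ge k$ for every root. These $n$ valuations have sum $nk$, so all equal $k$. The other $\theta-z_i$ are units.

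In (d), write $f=f_0+c\prod_{i\ne j}(x-z_i)$, with $f_0$ integral of degree less than $n$. Evaluation at $z_j$ shows that $c$ is a unit. Thus all roots are integral and $\operatorname{ord}_v(\theta-z_j)=-k$. The other $\theta-z_i$ are units by (2). ∎

**Lemma 3.3.** *Let $v\nmid n$, and let the $B_i$ be distinct $n$-th powers of units of $F_v$. For every étale $F_v$-algebra $A$ of degree $n$, there is a balanced datum $(z,B)$ with $F_v[x]/(f)\simeq A$. All nearby data have the same properties.*

*Proof.* Choose a generator of $A$ whose monic minimal polynomial $f$ is congruent to $x^n$ modulo $v$. Hensel's lemma gives integral $z_i$ with $f(z_i)=B_i$. Now apply (2) and Krasner's lemma. ∎

## 4. A local-global principle.

In this section $U_F$ is infinite. In particular, $d\ge2$.

**Theorem 4.1.** *Let $W$ be admissible, let $b_i\in F^*$ $(i\in I)$, and put $B_i=b_i^{W/2}$. Let $\Sigma$ be a finite set of places containing the archimedean places, the primes above $2$, the primes of norm at most $n$, and the primes at which some $b_i$ is not a unit. For each $v\in\Sigma$, let $(z_v,B)$ be a datum over $F_v$. Assume that, for all $i\ne j$,*

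*(i) some $\sigma_{ij}\in G_F$ satisfies (1) and fixes $\sqrt{b_i/b_j}$, and*

*(ii) $\displaystyle\sum_{v\in\Sigma}(b_i/b_j,\ z_{i,v}-z_{j,v})_v=0$.*

*Then there exists a datum $(z,B')$ over $F$ which is arbitrarily close to $(z_v,B)$ at every prime $v\in\Sigma$, is balanced at every prime outside $\Sigma$, and satisfies $B_i'\in B_iU_FF^{*n}$ for all $i$.*

By the product formula, conditions (ii) for $(i,j)$ and for $(j,i)$ are equivalent.

We first choose $z$ and then $B'$. Fix an ideal $\mathfrak m$, supported on $\Sigma$, such that $B'$ is close enough to $B$ whenever $B_i'/B_i\equiv1\pmod{\mathfrak m}$ for all $i$. Let $Q$ be a factorial divisible by $n$, $W$, $h_F$, $\operatorname{disc}(F)$, $\#(\mathcal O_F/\mathfrak m)^*$ and the norms of the primes in $\Sigma$.

**Lemma 4.2.** *Let $b\in F^*$ be such that $\sqrt b$ is fixed by some $\sigma$ satisfying (1). Let $L/F$ be a finite abelian extension containing $\sqrt b$. Then $\operatorname{Gal}(L/F(\sqrt b))$ has a set of generators each of which is the Frobenius of infinitely many primes of degree one modulo which $b^{W/2}$ has order prime to $Q$.*

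*Proof.* Put $G=G_{F(\sqrt b)}$ and $a=b^{W/2}$. Let $P$ be the set of rational primes $\ell$ with $\mu_\ell\subset F$. For $\ell\in P$, the group $\chi_\ell(G)$ is pro-$\ell$. Its elements congruent to $1$ modulo $\ell W$ form a subgroup which misses $\chi_\ell(\sigma)$, so the complement of this subgroup generates $\chi_\ell(G)$. As these groups have coprime orders, $G$ is generated by the open set
$$X=\{\rho\in G:\chi_\ell(\rho)\not\equiv1\ (\mathrm{mod}\ \ell W)\text{ for all }\ell\in P\}.$$

Let $\rho\in X$. Without leaving $X$ or changing $\rho|_L$, we may assume that $\chi_\ell(\rho)\ne1$ for every $\ell\mid Q$. Let $m$ be the product of the $\ell$-parts of $\chi_\ell(\rho)-1$ for $\ell\mid Q$, $\ell\notin P$. Put $m'=[F^{\rm ab}(a^{1/m}):F^{\rm ab}]$. Then $a$ is an $(m/m')$-th power in $F^{\rm ab}$. No prime of $P$ divides $m$, so Sah's lemma gives $a=c^{m/m'}$ with $c\in F^*$. The polynomial $x^{m'}-c$ is irreducible over $F^{\rm ab}$. After multiplying $\rho$ by an element of $G_{F^{\rm ab}}$, we may therefore assume that $\rho$ fixes an $m$-th root of $a$.

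By Chebotarev's theorem, infinitely many primes $\mathfrak r$ of degree one have Frobenius $\rho$ in any given finite Galois extension of $F$. Take this extension large enough. Then $a$ is both an $m$-th and a $W$-th power modulo $\mathfrak r$. For each $\ell\mid Q$, the $\ell$-part of $N\mathfrak r-1$ divides $m$ or $W$. Hence $a$ has order prime to $Q$ modulo $\mathfrak r$. ∎

**Proposition 4.3.** *There exists $z\in\mathcal O_{F,\Sigma}^I$, arbitrarily close to $z_v$ at every prime $v\in\Sigma$, with the following properties. Let $\mathcal D$ be the set of primes outside $\Sigma$ dividing some $z_i-z_j$ $(i<j)$.*

*(a) The primes in $\mathcal D$ have degree one. Their norms are distinct and prime to $Q$.*

*(b) Each $\mathfrak d\in\mathcal D$ divides just one difference $z_i-z_j$, and divides it exactly once. For this pair, $B_i/B_j$ has order prime to $Q$ modulo $\mathfrak d$.*

*(c) Every difference is divisible by some member of $\mathcal D$.*

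*Proof.* Let $\Sigma_1$ consist of $\Sigma$ and the primes dividing $Q$. For $v\in\Sigma_1\setminus\Sigma$, choose integral $z_{i,v}$ which are distinct modulo $v$. Condition (ii) still holds for $\Sigma_1$.

For $i<j$, the abelian extension $L_{ij}=F(\mu_{QW},\sqrt{b_i/b_j})$ is unramified outside $\Sigma_1$. Let $\rho_{ij}\in\operatorname{Gal}(L_{ij}/F)$ be the product over $v\in\Sigma_1$ of the local Artin symbols of $z_{i,v}-z_{j,v}$. It fixes $\sqrt{b_i/b_j}$ by (ii). Hence there is a finite set $\mathcal R_{ij}$ of primes as in Lemma 4.2, for $b=b_i/b_j$, such that
$$\rho_{ij}\,\sigma_{ij}\prod_{\mathfrak r\in\mathcal R_{ij}}\operatorname{Frob}_{\mathfrak r}=1\quad\text{on }L_{ij}.\tag{3}$$
We choose all these primes with distinct norms, prime to $Q$. At $\mathfrak r\in\mathcal R_{ij}$, choose an integral vector $z_{\mathfrak r}$ whose $(i,j)$-difference has valuation one and whose other differences are units. Let $\Sigma_2$ be the union of $\Sigma_1$ and all the $\mathcal R_{ij}$.

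Choose $z^0\in\mathcal O_{F,\Sigma_2}^I$ very close to $z_v$ at each prime $v\in\Sigma_2$. Choose a $\Sigma_2$-unit $\lambda$ which is very small at all these primes. Put $z=z^0+\lambda X$, with $X\in\mathcal O_F^I$. We apply Theorem 1.1 to the differences $z_i-z_j$, prescribing the signs of $z_{i,v}-z_{j,v}$ at the real places. Its local hypothesis holds because the residue fields outside $\Sigma_2$ have more than $n$ elements. We obtain $\gg Y^{d(n+1)}(\log Y)^{-n(n+1)/2}$ vectors $X$ for which each $z_i-z_j$ has a single prime factor $\mathfrak d_{ij}$ outside $\Sigma_2$, occurring once.

Only a negligible proportion of these vectors violate (a). Indeed, $N\mathfrak d_{ij}$ is a constant multiple of $|N_{F/\mathbb Q}(z_i-z_j)|$. So equality of two such norms confines $X$ to a hypersurface, which excludes $O(Y^{d(n+1)-1})$ vectors. There are $O(Y^{d/2})$ primes of norm $O(Y^d)$ which have degree greater than one or lie above a fixed finite set of rational primes. Each gives $O((\log Y)^d)$ possible values of $z_i-z_j$. This excludes $O(Y^{dn+d/2}(\log Y)^d)$ more vectors.

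Fix one of the remaining vectors. Artin reciprocity and (3) show that the Frobenius of $\mathfrak d_{ij}$ in $L_{ij}$ is $\sigma_{ij}$. Thus $b_i/b_j$ is a square modulo $\mathfrak d_{ij}$, and $(N\mathfrak d_{ij}-1)/W$ is an integer prime to $Q$. The order of $B_i/B_j$ modulo $\mathfrak d_{ij}$ divides this integer. This proves (b), and (c) is clear. ∎

Fix such a $z$, and let $\mathfrak D$ be the product of the primes in $\mathcal D$. Write $(\mathcal O_F/\mathfrak D)^*=\Delta\times\Delta'$, where $\#\Delta$ divides a power of $Q$ and $\#\Delta'$ is prime to $Q$. Define $t_0,\dots,t_n\in\Delta'$ as follows. If $\mathfrak d\in\mathcal D$ divides $z_i-z_j$, with $i<j$, then
$$t_i\equiv B_j/B_i,\qquad t_k\equiv1\quad(k\ne i)\pmod{\mathfrak d}.\tag{4}$$
Further, set
$$c_{ij}=(z_i-z_j)^n/B_i\qquad(i\ne j).$$

**Proposition 4.4.** *There exist a power $M$ of $Q$ and principal primes $\mathfrak q_j=(\pi_j)\notin\Sigma\cup\mathcal D$ $(j\in I)$, unramified and of degree one over rational primes $p_j$, such that*

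*(a) the component of $\pi_j$ in $\Delta'$ is $t_j$;*

*(b) $p_j\equiv1\pmod M$, and the integers $p_j(p_j-1)/M$ are pairwise coprime and prime to $Q\cdot\#\Delta'$;*

*(c) for $i\ne j$, the group $\Gamma_j=(\mathcal O_{\mathfrak q_j}^*)^M$ contains $c_{ij}$ and is topologically generated by $\pi_i^M$.*

*Proof.* For fixed $j$, the $c_{ij}$ are multiplicatively independent by Proposition 4.3(b),(c). Let $M$ be a large power of $Q$. By Theorem 1.3, the field
$$E_1=H\bigl(\mu_{MQ},\ c_{ij}^{1/M}:i\ne j\bigr)$$
has an automorphism which fixes $H$, fixes an $M$-th root of each $c_{ij}$, and acts on $\mu_{MQ}$ with exponent $1+M$. One $M$ works for all $j$. The degree of $E_1/F$ divides a power of $Q$. A prime ramified in $E_1/F$ divides $Q$ or belongs to $\mathcal D$.

Let $E_2/F$ be generated by the square roots of $(-1)^{(\ell-1)/2}\ell$, where $\ell$ runs over the norms of the primes in $\mathcal D$. Each such $\ell$ is unramified in $F$. Since $d\ge2$, some prime above $\ell$ lies outside $\mathcal D$, and that prime is unramified in $E_1$. Hence these square roots are independent over $E_1$.

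Let $E_3/F$ be the maximal subextension of degree prime to $Q$ of the ray class field modulo $\mathfrak D$. Its Galois group is $\Delta'$ modulo the image of $U_F$. It is linearly disjoint from $E_1E_2$, since the degrees are coprime.

Let $E$ be the Galois closure of $E_1E_2E_3$ over $\mathbb Q$. Choose an element of $\operatorname{Gal}(E/F)$ which acts on $E_1$ as above, moves each of the given square roots, and corresponds to $t_j$ on $E_3$. Every large rational prime $p$ in its Frobenius class lies below a prime $\mathfrak q$ of $F$ of degree one with this Frobenius. Then $\mathfrak q$ has a generator $\pi$ with component $t_j$ in $\Delta'$, and the $c_{ij}$ are $M$-th powers in $\mathcal O_{\mathfrak q}^*$. Moreover $p\equiv1+M\pmod{MQ}$, and $p$ is a non-residue modulo each $\ell$ above. So $(p-1)/M$ is prime to $M\operatorname{disc}(E)$, and Lemma 1.2 applies.

We obtain, for each $j$, a set $\mathcal P_j$ of $\gg x/(\log x)^2$ such generators $\pi$. Their norms $p\in(x,2x]$ are distinct, and every prime factor of $(p-1)/M$ exceeds $x^\delta$. After multiplication by units congruent to $1$ modulo $\mathfrak D$, all these generators have size $O(x^{1/d})$.

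Fix $\pi\in\mathcal P_j$, with prime $\mathfrak q$ and norm $p$, and let $i\ne j$. Call an element $\pi'\in\mathcal P_i$ of norm $p'$ *bad for $\pi$* in any of the following cases:

- $p'=p$;
- $(p-1)/M$ and $(p'-1)/M$ have a common prime factor;
- $\pi'$ is an $\ell$-th power in $\mathcal O_{\mathfrak q}^*=\mathbb Z_p^*$ for some prime $\ell\mid p(p-1)/M$.

We claim that only $O(x^{1-\delta})$ elements are bad for $\pi$. Since $(p-1)/M$ has $O(1)$ prime factors, all larger than $x^\delta$, this is clear in the first two cases.

For the third case, note that a nonzero element of $\mathfrak q^k$ has size at least $x^{k/d}$. So, for $k=1,2$, a residue class modulo $\mathfrak q^k$ contains $O(1)$ integers of size $O(x^{k/d})$. If $\ell\mid(p-1)/M$, the $\ell$-th powers occupy $(p-1)/\ell=O(x^{1-\delta})$ classes modulo $\mathfrak q$, as required. The $p$-th powers occupy $p-1$ classes modulo $\mathfrak q^2$. If $T$ elements of $\mathcal P_i$ are $p$-th powers, their pairwise products give at least $T^2/2$ distinct integers of size $O(x^{2/d})$ in these classes. Thus $T=O(x^{1/2})$, which proves the claim.

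For large $x$ we can therefore choose $\pi_j\in\mathcal P_j$ so that none is bad for another. Then (a) holds by construction. Part (b) follows because $(p_i-1)/M<x<p_j$ and all prime factors involved exceed $x^\delta$. Part (c) follows because $\Gamma_j\simeq\mathbb Z/\frac{p_j-1}{M}\mathbb Z\times\mathbb Z_{p_j}$ is procyclic. ∎

*Proof of Theorem 4.1.* Choose $u\in U_F^M$ of infinite order with $u\equiv1\pmod{\mathfrak m\mathfrak D}$. Let $M'$ be a power of $Q$ divisible by $M$ and by $\#\Delta$.

Fix $i$. By Proposition 4.4, the group $\Gamma=\prod_{j\ne i}\Gamma_j$ is procyclic and is generated by $\pi_i^{nM'}$. Since $u$ has infinite order, its component in each factor $\mathbb Z_{p_j}$ is nonzero. Hence the closure $\overline{\langle u\rangle}$ has finite index in $\Gamma$, and this index is prime to $\#\Delta'$. The Chinese remainder theorem gives a positive multiple $k_i$ of $M'$ such that
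$$nk_i\equiv1\pmod{\#\Delta'},\qquad\pi_i^{nk_i}\in(c_{ij})_{j\ne i}\cdot\overline{\langle u\rangle}.$$

Having fixed all the $k_i$, we can choose powers $u_i$ of $u$ such that
$$u_i\pi_i^{nk_i}\equiv c_{ij}\pmod{\mathfrak q_j^{nk_j}}\qquad(j\ne i).$$
Put $B_i'=u_i\pi_i^{nk_i}B_i$. Then $B_i'/B_i$ is congruent to $1$ modulo $\mathfrak m$ and to $t_i$ modulo $\mathfrak D$. The datum $(z,B')$ is balanced at each $\mathfrak q_j$ by Lemma 3.2(c). It is balanced at every other prime outside $\Sigma$ by (4) and Lemma 3.2(b). ∎

## 5. Capitulation in prescribed degree.

The main result of the paper is the following.

**Theorem 5.1.** *Assume that $U_F$ is infinite. Let $n\ge2$, and let $C$ be a subgroup of $C_{F,S}$. Assume that one of the following conditions holds:*

*(a) $F$ has a real place, $W=2$, $nC=0$ and $\operatorname{rank}C<n$; or*

*(b) $W$ is admissible for $F$, $\frac{n}{(n,W)}\,C=0$ and $\operatorname{rank}C\le n$.*

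*Then there exist infinitely many extensions $K/F$ of degree $n$, whose Galois closure has group $S_n$, such that*
$$C\subset\operatorname{Ker}j_{K/F,S}\qquad\text{and}\qquad(n,W)\cdot\operatorname{Ker}j_{K/F,S}\subset C.$$

For even $n$, the following lemma will allow us to satisfy condition (ii) of Theorem 4.1.

**Lemma 5.2.** *Let $\langle\ ,\ \rangle$ be any bilinear form on $V=\mathbb F_2^{n-1}$. There exist $y\in V$, a partition $I=I_+\sqcup I_-$ with $0\in I_-$ and $n\in I_+$, and vectors $x_0,\dots,x_n\in V$, with the following properties. We have $x_0=x_n=0$, and $x_1,\dots,x_{n-1}$ is a basis. The form $q(x)=\langle x,x\rangle+\langle x,y\rangle$ satisfies, for $i<j$,*
$$q(x_i+x_j)=1\iff i\in I_+\text{ and }j\in I_-.\tag{5}$$

*Proof.* Summing over $y$ first, we find that
$$\sum_{x,y\in V}(-1)^{\langle x,x\rangle+\langle x,y\rangle}=\#V\cdot\#\{x:\langle x,V\rangle=0\}>0.$$
So, for some $y$, the quadratic form $q$ has positive Gauss sum. By the classification of quadratic forms over $\mathbb F_2$, it is an orthogonal sum of hyperbolic planes and a zero form. Thus $V$ has a basis $e_1,\dots,e_a,f_1,\dots,f_b$, with $b\le a$, such that $q$ vanishes on the span of the $e_k$ and on the span of the $f_l$, while $q(e_k+f_l)=\delta_{kl}$.

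Replace $f_l$ by $f_1+\dots+f_l$. Then $q(e_k+f_l)=1$ exactly when $k\le l$. Let $x_0,\dots,x_n$ be the sequence
$$0,\ e_1,\ f_1,\ \dots,\ e_b,\ f_b,\ e_{b+1},\ \dots,\ e_a,\ 0,$$
and let $I_-$ consist of $0$ and the positions of the $f_l$. ∎

*Proof of Theorem 5.1.* For odd $n$, (a) is contained in (b). We construct local data in case (b), then in case (a) with $n$ even, and finish both cases together.

In each construction the $B_i$ are distinct, and **we take $z_v=B$ at every place where no other choice is specified**. The set $\Sigma$ is as in Theorem 4.1. We also require it to contain $S$, the places where another choice is made, and the primes at which some $B_i-B_j$ is not a unit.

*Step 1: case (b).* Put $n'=n/(n,W)$ and $W'=W/(n,W)$, so that $(n',W')=1$. Choose distinct primes $\mathfrak p_1,\dots,\mathfrak p_n\notin S$, of norm greater than $n$, whose classes generate $C$. Let $a_i$ generate the $S$-ideal $\mathfrak p_i^{n'}$. Put $b_0=1$ and $b_i=a_i^{-2}$ for $i\geq1$. Then $B_i=a_i^{-W}$ generates $(\mathfrak p_i^{-W'})^n$, and the classes of the $\mathfrak p_i^{-W'}$ still generate $C$.

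At $\mathfrak p_i$, choose a datum as in Lemma 3.2(d), with $k=W'$. By Lemma 3.2(a),(d), the local data are balanced at every prime outside $S$. Conditions (i) and (ii) hold because the $b_i$ are squares. In this case we regard $I$ as a single *block*.

*Step 2: case (a), $n$ even.* Here $b_i=B_i$. Let $v_0$ be a real place. Choose $n-1$ ideals, prime to $2$ and to $S$, whose classes generate $C$. Choose generators, positive at $v_0$, of their $n$-th powers as $S$-ideals. Extending multiplicatively, we get an ideal $\mathfrak a_x$ and a generator $A_x$ of the $S$-ideal $\mathfrak a_x^n$ for each $x\in\mathbb Z^{n-1}$.

Since $n$ is even, $F(\sqrt{A_x})/F$ is unramified outside $S$ and $2$. Let $\langle x,y\rangle\in\mathbb F_2$ be the Artin symbol of $\mathfrak a_y$ in this extension. This defines a bilinear form on $\mathbb F_2^{n-1}$. Apply Lemma 5.2. Lift $y$ and the $x_i$ to $\mathbb Z^{n-1}$ so that $x_0=x_n=0$ and the other $x_i$ form a basis. The blocks are now $I_+$ and $I_-$.

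Choose distinct primes $\mathfrak p,\mathfrak p_0,\dots,\mathfrak p_n$, outside $S$ and of odd norm greater than $n$. We require them to have the same Artin symbols as $\mathfrak a_y,\mathfrak a_{x_0}^{-1},\dots,\mathfrak a_{x_n}^{-1}$, respectively, in the abelian extension of $F$ generated by $H$ and all the $\sqrt{A_x}$. Write $\mathfrak p_i^{-1}=\alpha_i\mathfrak a_{x_i}$, with $\alpha_i\in F^*$. Let $\mathfrak l,\mathfrak l'$ be two primes above a large rational prime $\ell$ which splits completely in $F$. Choose $\tau\in F^*$ such that
$$\tau<0\text{ at }v_0,\qquad\tau\equiv1\pmod{\mathfrak p\,\mathfrak p_0\cdots\mathfrak p_n},\qquad\operatorname{ord}_{\mathfrak l}\tau=1,\qquad\operatorname{ord}_{\mathfrak l'}\tau=0.$$
Set
$$B_i=\alpha_i^nA_{x_i}\quad(i\in I_+),\qquad B_i=\tau\alpha_i^nA_{x_i}\quad(i\in I_-).$$
If $i,j$ lie in one block, then $B_i/B_j$ generates the $S$-ideal $(\mathfrak p_j\mathfrak p_i^{-1})^n$. The classes of these ideals $\mathfrak p_j\mathfrak p_i^{-1}$ generate $C$, because each block contains an index with $x_j=0$.

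We make three special local choices:

- at each $\mathfrak p_i$, a datum as in Lemma 3.2(d), with $k=1$;
- at $\mathfrak p$, the vector $z_{\mathfrak p}=\lambda B$, where $\lambda$ is a uniformizer;
- at $v_0$, the vector $z_{v_0}=(0,1,\dots,n)$.

By Lemma 3.2(a),(d), pairs within a block are balanced at every prime outside $S$.

We check (i). If $i,j$ lie in one block, complex conjugation at $v_0$ serves as $\sigma_{ij}$. Otherwise $F(\sqrt{B_i/B_j})$ ramifies at $\mathfrak l$ but not at $\mathfrak l'$. These two primes have the same inertia group in $F(\mu_\infty)/F$, so $\sqrt{B_i/B_j}\notin F(\mu_\infty)$. Hence some $\sigma_{ij}$ with $\chi(\sigma_{ij})=-1$ fixes this square root.

We check (ii). If $z_v=B$ everywhere, the sum in (ii) vanishes by the product formula. So it suffices to add up the changes caused by the three special choices. Put $x=x_i+x_j$.

At $\mathfrak p_l$, the element $B_i/B_j$ has the square class of $A_x$. Therefore
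$$(B_i/B_j,\ t)_{\mathfrak p_l}=\langle x,x_l\rangle\operatorname{ord}_{\mathfrak p_l}t.$$
This vanishes for $t=B_i-B_j$. Indeed, if $l\in\{i,j\}$, the valuation of $t$ is the even number $-n$. For other $l$, either $t$ is a unit or $B_i/B_j\equiv1$ is a square. For the new datum, $z_i-z_j$ has valuation $-1$ if $l\in\{i,j\}$, and valuation $0$ otherwise. The primes $\mathfrak p_l$ thus contribute $\langle x,x_i\rangle+\langle x,x_j\rangle=\langle x,x\rangle$.

The change at $\mathfrak p$ is $(B_i/B_j,\lambda)_{\mathfrak p}=\langle x,y\rangle$. So the total change at the primes is $q(x_i+x_j)$.

If $i,j$ lie in one block, this is zero by (5), and the symbol at $v_0$ is zero because $B_i/B_j>0$. Otherwise we may assume that $i\in I_+$ and $j\in I_-$. At $v_0$ we then have $B_i/B_j<0<B_i-B_j$. The symbol there changes from $0$ to $(-1,i-j)_{v_0}$, which is $1$ exactly when $i<j$. By (5), this cancels $q(x_i+x_j)$. Thus (ii) holds.

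*Step 3: conclusion.* Put $E=F(\mu_n,B_0^{1/n},\dots,B_n^{1/n})$. At finitely many further large primes which split completely in $E$, we prescribe étale algebras by Lemma 3.3. This does not affect (ii), since the $b_i$ are squares at these primes. We prescribe, at distinct primes:

- unramified algebras of types $(n)$, $(n-1,1)$ and $(2,1,\dots,1)$;
- a totally ramified field, at a prime of arbitrarily large norm;
- for each $c\in\mathcal S$ with $c\notin E^{*n}$, a totally ramified field at a prime where $c$ is a unit but not an $n$-th power.

Here $\mathcal S$ is a finite set of representatives, modulo $F^{*n}$, for the generators of $n$-th powers of $S$-ideals. The primes in the last item exist by Chebotarev's theorem applied to $E(c^{1/n})/F$.

Theorem 4.1 now gives a datum $(z,B')$ over $F$. Its polynomial is irreducible of degree $n$. Its Galois group contains an $(n-1)$-cycle and a transposition, so it is $S_n$. Let $K$ be generated by a root. The second item above yields infinitely many such fields. Pairs within a block are balanced at every prime outside $S$, and $B_i'/B_i\in U_FF^{*n}$. Hence $C$ capitulates in $K$, by Lemma 3.1.

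Finally, suppose that an $S$-ideal $\mathfrak c$ acquires a generator $\beta$ in $K$. Then $c=N_{K/F}\beta$ generates $\mathfrak c^n$. Changing $\mathfrak c$ within its class, we may assume that $c\in\mathcal S$. At a prime not dividing $n$, a unit which is a norm from a totally ramified extension of degree $n$ is an $n$-th power. So the third item forces $c\in E^{*n}$. By Kummer theory, $c=\kappa\prod B_i^{m_i}$ with $\kappa\in F^*\cap F(\mu_n)^{*n}$. Put $g=(n,W)$. Sah's lemma and (1) give
$$c^g\equiv\prod_iB_i^{gm_i}\pmod{F^{*n}}.$$
In the situation of Step 2, the valuation at $\mathfrak l$ shows that $\tau$ occurs on the right with exponent divisible by $n$. In both cases, extracting $n$-th roots of $S$-ideals shows that the class of $\mathfrak c^g$ lies in $C$. ∎

**Corollary 5.3.** *Let $F$ have a real place and let $n\geq3$ be odd. A subgroup of $C_{F,S}$ of rank at most $n$ is the $S$-capitulation kernel of an extension of degree $n$ if and only if it is killed by $n$.*

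*Proof.* The case $F=\mathbb Q$ is trivial. Otherwise apply Proposition 2.1 and Theorem 5.1(b) with $W=2$. ∎

For imaginary quadratic fields, a preliminary quadratic extension supplies the missing units.

**Proposition 5.4.** *Let $F$ be imaginary quadratic, with $C_F$ not cyclic, and let $n\geq2$. Every subgroup $C\subset C_{F,S}$ with $nC=0$ and $\operatorname{rank}C\le n$ capitulates in an extension of degree $2n$.*

*Proof.* The discriminant of $F$ is not $-3$, $-4$, $-8$ or $-24$, so it has a prime factor $p\ge5$. Define $a\in\widehat{\mathbb Z}^*$ by $a_\ell=-1$ for $\ell\ne p$, taking $a_p\not\equiv1\pmod p$ with Legendre symbol opposite to that of $-1$. The quadratic character of $F$ is trivial on $a$. Hence $a=\chi(\sigma)$ for some $\sigma\in G_F$, and $\sigma$ satisfies (1) with $W=2$. In any biquadratic extension of $F$, this $\sigma$ fixes a quadratic subextension $F_1$. Then $U_{F_1}$ is infinite and $2$ is admissible for $F_1$.

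If $n$ is odd, apply Theorem 5.1(b) to the image of $C$ in the $S$-class group of $F_1$.

If $n$ is even, define $\mathfrak a_x$ and $A_x$ over $F$ as in Step 2, now for $x\in\mathbb Z^n$. Since $\sigma$ moves $\sqrt{-1}$, we can choose the signs so that $\sigma$ fixes every $\sqrt{A_x}$. Over $F_1$ the form $\langle\ ,\ \rangle$ is zero, because $N_{F_1/F}\mathfrak a_y=\mathfrak a_y^2$. Carry out Step 2 over $F_1$ with the single block $I_+=I$, with $x_0=y=0$, and with $x_1,\dots,x_n$ the standard basis. Neither $\tau$ nor $v_0$ is needed. Condition (i) holds with $\sigma_{ij}=\sigma$, and (ii) holds because $q=0$. Step 3 gives the required extension of degree $n$ of $F_1$. ∎

## 6. The least degree.

Let $e$ and $r$ be the exponent and the rank of $C_{F,S}$. Let $m_{F,S}$ be the least degree of an extension in which all of $C_{F,S}$ capitulates.

**Theorem 6.1.** *The integer $m_{F,S}$ is divisible by $e$ and is at least $(e+r)/(s+2)$. Further:*

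*(a) If $F$ has a real place, then $m_{F,S}\le e+r$. If moreover $r<e$, then $m_{F,S}=e$, and the degrees of the extensions in which $C_{F,S}$ capitulates are exactly the multiples of $e$.*

*(b) If $F$ is totally imaginary, $d>2$ and $W$ is admissible, then $m_{F,S}\le We+r$. If moreover $(e,W)=1$ and $r\le e$, then $m_{F,S}=e$.*

*(c) If $F$ is imaginary quadratic, then $m_{F,S}\le2(e+r)$. If moreover $r\le e$, then $m_{F,S}$ is $e$ or $2e$.*

*In particular, for the ordinary class group, $m_F\asymp e+r$ with constants depending only on $d$.*

*Proof.* Proposition 2.1 gives $e\mid m_{F,S}$ and $r\le(s+1)m_{F,S}$, whence the lower bound. We may assume that $e>1$, so that $F\ne\mathbb Q$.

For (a), apply Theorem 5.1(a) to any multiple $n$ of $e$ which exceeds $r$. The least such $n$ is at most $e+r$.

For (b), apply Theorem 5.1(b) to the least multiple $n$ of $We$ with $n\ge r$. Under the additional hypotheses, apply it with $n=e$.

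For (c), suppose first that $C_{F,S}$ is cyclic, generated by the class of $\mathfrak a$, with $\mathfrak a^e=(a)$. Then it capitulates in $F(a^{1/e})$. Otherwise apply Proposition 5.4 to the least multiple $n$ of $e$ with $n\ge r$.

The last assertion follows because $s\le d$ for the ordinary class group, and $W$ can be chosen in terms of $d$ alone. ∎

**Example 6.2.** Let $F$ have a real place. A subgroup of $C_F$ isomorphic to $(\mathbb Z/3\mathbb Z)^3$ is the capitulation kernel of infinitely many cubic extensions of $F$. If $C_F\simeq(\mathbb Z/6\mathbb Z)^5$, then every ideal of $F$ becomes principal in an extension of degree $6$, whereas the Hilbert class field has degree $7776$.

**Remark 6.3.** The hypothesis on $U_F$ cannot be removed from Theorem 5.1. Indeed, let $F$ be imaginary quadratic. By Proposition 2.1, a subgroup $(\mathbb Z/3\mathbb Z)^3$ of $C_F$ can capitulate in a cubic extension only if that extension is unramified outside $3$, and there are finitely many of these.

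Two questions are left open. The first is whether the rank in Theorem 5.1 can be raised to the bound $(n-1)s$ of Proposition 2.1. The second is whether $m_F=e$ for every totally imaginary field with $r<e$.
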